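\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathbf P}
\newcommand{\fA}{\mathfrak A}
\newcommand{\Op}{\operatorname{Op}}
\numberwithin{equation}{section}

\begin{document}

\title[Global Control of Fifth Order KdV]{Small-Time Global Control and Stabilization of the Periodic Fifth Order Korteweg-de Vries Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that fifth order Korteweg-de Vries type equations on the torus can be steered between any two states of equal mean in $H^s(\T)$, $s\ge0$, in any positive time, by a force supported in a given open interval. The coefficients are arbitrary, and for $s>3/2$ the control is as regular as the states. Global exponential stabilization is obtained for the equations that conserve the $L^2$ norm. The main tool is a high frequency wave whose averaged effect carries the solution into the control region.
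\end{abstract}
\maketitle

\section{Introduction}

We consider the forced fifth order Korteweg-de Vries (KdV) type equation
\begin{equation}\label{eq}
\begin{split}
Pu:={}&\partial_tu-\partial_x^5u+\beta_0\partial_x^3u+\beta_1\partial_xu\\
&+c_0u\partial_xu+c_1u^2\partial_xu+c_2\partial_xu\partial_x^2u+c_3u\partial_x^3u=F
\end{split}
\end{equation}
for a real function $u$ on $\T=\R/2\pi\Z$, with real coefficients. The family contains the second member of the KdV hierarchy, for which $(c_1,c_2,c_3)=(-30,20,10)$ and the other coefficients vanish, and the Kawahara equation, for which $c_1=c_2=c_3=0$. The unforced flow preserves the mean $[u]$. It preserves the $L^2$ norm when $c_2=2c_3$, as in both examples.

The last two terms of $P$ lose too many derivatives for a direct iteration. For $\beta_0=\beta_1=c_0=0$, Kato and Tsugawa \cite{KT} proved unconditional local well-posedness in $H^s(\T)$, $s\ge1$, and McConnell \cite{Mc} proved local well-posedness for $s>35/64$. The integrable equation is well-posed in $L^2(\T)$ by work of Kappeler and Molnar \cite{KM}.

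Fix a nonnegative $g\in C^\infty(\T)$ with $\int_\T g=1$, whose support may be arbitrarily small. Following Russell and Zhang \cite{RZ}, we use the mean-preserving forces
\[
Gh=g\Big(h-\int_\T gh\,dx\Big).
\]
The \emph{exact control problem} is to join two given states by a solution of \eqref{eq} with such a force. The \emph{stabilization problem} is to find a feedback of this form that makes solutions converge to their mean. Below, $D^r$ multiplies the Fourier mode $\xi$ by $\max(1,|\xi|)^r$, $\|u\|_s=\|D^su\|_{L^2}$, $\|u\|=\|u\|_0$, and $H_0^s$ is the subspace of $H^s=H^s(\T)$ with mean zero.

For KdV, both problems were solved for small data in \cite{RZ}. Laurent, Rosier and Zhang treated large data by means of the following result.

\begin{TB}\cite[Theorem 1.2]{LRZ}
Let $s\ge0$ and $y_0\in H^s$. The solution of $y_t+y_{xxx}+yy_x=-GG^*y$, $y(0)=y_0$, is global and converges to $[y_0]$ in $H^s$ at an exponential rate.
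\end{TB}

The resulting control time depends on the size of the data, and \cite[Remark 1.5]{LRZ} asks whether this is necessary. Analogous large-time results hold for the Kawahara equation \cite{ZZ} and for higher order equations with nonlinearity $uu_x$ \cite{CKV}. The global results in short time that we know of use forces acting on the whole domain: an additional control constant in space for KdV \cite{Ch}, or finitely many Fourier modes for approximate control of the Kawahara equation \cite{AM}.

When $(c_2,c_3)\ne(0,0)$, Glass and Guerrero \cite{GG} proved local boundary controllability to trajectories. On the torus, the best result known to us is that of Flores and Smith, who adapted the dissipative control of Linares and Rosier \cite{LR}.

\begin{TA}\cite{FS}
Let $s>2$.
\begin{enumerate}
\item[(i)] Given $T>0$ and sufficiently small $u_0,u_1\in H_0^s$, there is $h\in L^2(0,T;H^{s-3/2})$ for which \eqref{eq} with $F=-GD^3Gu+Gh$ has a solution in $C([0,T];H^s)$ going from $u_0$ to $u_1$.
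\item[(ii)] For sufficiently small $u_0\in H_0^s$, \eqref{eq} with $F=-GD^3Gu$ has a global solution in $C([0,\infty);H^s)\cap L^2_{\rm loc}([0,\infty);H^{s+3/2})$, and $\|u(t)\|_s\le Ce^{-\lambda t}\|u_0\|_s$ with $C,\lambda>0$ independent of $u_0$.
\end{enumerate}
\end{TA}

Our main theorem removes the smallness assumption from (i) while keeping the time arbitrary. It also lowers the regularity to $L^2$. For $s>3/2$ it eliminates the loss of derivatives in the control, a limitation pointed out in \cite{FS}.

\begin{theorem}\label{T1}
Let the coefficients in \eqref{eq} be arbitrary. Let $T>0$, $s\ge0$, and let $u_0,u_1\in H^s$ satisfy $[u_0]=[u_1]$.
\begin{enumerate}
\item[(i)] For each $\alpha\in(1,2)$ there is $h\in L^2(0,T;H^{s-\alpha})$ such that \eqref{eq} with $F=-GD^{2\alpha}Gu+Gh$ has a solution
\[
u\in C([0,T];H^s)\cap L^2(0,T;H^{s+\alpha}),\qquad u(0)=u_0,\quad u(T)=u_1.
\]
\item[(ii)] If $s>3/2$, there is $h\in L^2(0,T;H^s)$ such that \eqref{eq} with $F=Gh$ has a solution $u\in C([0,T];H^s)$ with $u(0)=u_0$ and $u(T)=u_1$.
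\end{enumerate}
\end{theorem}

Given $h$ and $u_0$, the solution in (i) is unique in the admissible class defined in Section \ref{S2}. The solution in (ii) is unique in $C([0,T];H^2)$ when $s\ge2$. The feedback of Theorem A also works for rough data, and for large data when the $L^2$ norm is conserved.

\begin{theorem}\label{T2}
Let $\mu\in\R$. There are $\lambda>0$ and $R_0\in(0,\infty]$, with $R_0=\infty$ if $c_2=2c_3$, for which the following holds. If $s\ge0$, $u_0\in H^s$, $[u_0]=\mu$ and $\|u_0-\mu\|\le R<R_0$, then \eqref{eq} with $F=-GD^3Gu$ has a unique admissible global solution, and
\[
\|u(t)-\mu\|_s\le C(s,R)e^{-\lambda t}\|u_0-\mu\|_s,\qquad t\ge0.
\]
\end{theorem}

We do not prove Theorem \ref{T1}(ii) for $s\le3/2$, nor large data stabilization for $c_2\ne2c_3$, and we give no estimate of the cost of the control.

The large data part of Theorem \ref{T1} rests on the following mechanism. We send a wave $2b(t)\cos(k^5t+kx)$, $k\gg1$, through the uncontrolled region. On average it adds a drift $\Gamma b^2\partial_x$ to the equation for the slow part of the solution, where
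\begin{equation}\label{Gamma}
\Gamma=2c_1-\tfrac25(c_2-c_3)(c_2-3c_3).
\end{equation}
A strong drift empties that region as fast as we like. If $\Gamma=0$, a wave of amplitude $k$ or $k^2$ produces instead a drift or a fast KdV flow. This is in the spirit of Coron's return method \cite{Co}, of \cite{Ch}, and of the use of oscillating controls in \cite{AS}. A related drift appears in the periodic Cauchy theory \cite{KM,Mc}. We pass from high order approximate solutions to exact ones as in nonlinear geometric optics \cite{Gu}. The difficulty is to invert the equation linearized at the wave with only polynomial loss in $k$.

For rough data we use Bourgain spaces with built-in dissipation, as in \cite{MR} and, for localized damping, \cite{FOS}. Part (ii) uses a corrected energy \cite{Kw} and a normal form \cite{Sh}. Conjugation methods were used for small data control of quasilinear equations in \cite{ABH,BFH}.

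Section \ref{S2} collects the basic estimates, and Section \ref{S3} proves Theorem \ref{T2}. Section \ref{S4} establishes approximate controllability in short time. Theorem \ref{T1} is proved in Section \ref{S5}.

\section{Preliminaries and Linear Estimates}\label{S2}

Subtracting a constant from $u$ changes only $\beta_0,\beta_1,c_0$, and $G$ annihilates constants. We therefore assume that solutions on $\T$ have mean zero. Put
\[
c=c_3,\qquad d=c_2-2c_3,\qquad \nu=d-c,\qquad p(u)=\beta_1u+\tfrac12c_0u^2+\tfrac13c_1u^3.
\]
Then
\[
Pu=\partial_tu-\partial_x^5u+\partial_x\mathcal F(u),\qquad
\mathcal F(u)=\beta_0u_{xx}+p(u)+\tfrac c2(u^2)_{xx}+\tfrac\nu2u_x^2 .
\]
We also write $Pu=\Lambda u+\mathcal N(u)$. Here $\Lambda$ has symbol $i(\tau-\phi(\xi))$, with $\phi(\xi)=\xi^5+\beta_0\xi^3-\beta_1\xi$, and $\mathcal N(u)=Q(u,u)+\frac{c_1}3\partial_x(u^3)$. The bilinear operator $Q$ has symbol
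\[
q(\xi_1,\xi_2)=\tfrac i2\xi\,(c_0-c\xi^2-\nu\xi_1\xi_2),\qquad \xi=\xi_1+\xi_2 .
\]
The resonance function is
\begin{equation}\label{res}
\Omega=\phi(\xi)-\phi(\xi_1)-\phi(\xi_2)=\xi\xi_1\xi_2\big(5(\xi_1^2+\xi_1\xi_2+\xi_2^2)+3\beta_0\big).
\end{equation}

Fix $\alpha\in(1,2)$. In the Fourier basis $G$ has the Hermitian matrix
\[
G_{\xi\eta}=\hat g(\xi-\eta)-2\pi\hat g(\xi)\hat g(-\eta),\qquad \hat g(0)=1/2\pi .
\]
It decays rapidly off the diagonal. Also $\inf_{\xi\ne0}G_{\xi\xi}>0$, because $2\pi|\hat g(\xi)|$ is less than one for $\xi\ne0$ and tends to zero. Hence $GD^{2\alpha}G=\mathsf a(D)+\mathcal O$, where $\mathsf a(\xi)\approx|\xi|^{2\alpha}$, the operator $\mathcal O$ has zero diagonal, and $|\mathcal O_{\xi\eta}|\le C_n|\eta|^{2\alpha}\langle\xi-\eta\rangle^{-n}$ for all $n$. For functions of mean zero define
\[
\|u\|_{X^{s,b}}=\big\||\xi|^s\varpi^b\hat u\big\|_{L^2(\R\times\Z)},\qquad
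\varpi(\tau,\xi)=|\xi|^{2\alpha}+|\tau-\phi(\xi)|.
\]

\begin{lemma}\label{Llin}
Let $0<b<1/2$. There is $\delta>0$ such that, for $T\le1$, the solution of $(\Lambda+\mathsf a(D))v=f$, $v(0)=v_0$, satisfies
\begin{multline*}
\|v\|_{C([0,T];H^s)}+\|v\|_{L^2(0,T;H^{s+\alpha})}+T^{-\delta}\|1_{[0,T]}v\|_{X^{s,b}}\\
\le C(\|v_0\|_s+\|f\|_{X^{s,-b}}).
\end{multline*}
\end{lemma}

\begin{proof}
Define $v_1$ by $\hat v_1=\hat f/(i(\tau-\phi)+\mathsf a)$. It lies in $X^{s,1-b}\subset X^{s,1/2}\cap C_b(\R;H^s)$. For $t\ge0$,
\[
v=v_1+e^{it\phi(D)-|t|\mathsf a(D)}(v_0-v_1(0)),
\]
and the last term also lies in $X^{s,1/2}\cap C_b(\R;H^s)$. Note that $X^{s,1/2}\subset L^2(\R;H^{s+\alpha})$. For $b<b'<1/2$, multiplication by $1_{[0,T]}$ is bounded on $H^{b'}(\R)$, and so on $X^{s,b'}$, uniformly in $T$. Interpolate this with $\|1_{[0,T]}v\|_{X^{s,0}}\le CT^{1/4}\|v\|_{X^{s,1/4}}$.
\end{proof}

\begin{lemma}\label{Lmult}
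For $b<1/2$ close enough to $1/2$, the maps $\mathcal Ou_1$, $Q(u_1,u_2)$ and $\partial_x(u_1u_2u_3)$ are bounded from products of $X^{0,b}$ to $X^{0,-b}$. For $s\ge0$,
\[
\|\mathcal Ou+\mathcal N(u)\|_{X^{s,-b}}\le C_s(1+\|u\|_{X^{0,b}})^2\|u\|_{X^{s,b}} .
\]
\end{lemma}

\begin{proof}
For integers $\xi\ne\eta$ we have $1+|\phi(\xi)-\phi(\eta)|\gtrsim\eta^4$. Therefore
\[
\varpi(\tau,\xi)\varpi(\tau,\eta)\gtrsim|\eta|^{4+2\alpha}\langle\xi-\eta\rangle^{-4}.
\]
This bounds $\mathcal O$ for every $s$ once $(4+2\alpha)b\ge2\alpha$, which is possible since $\alpha<2$.

For the other maps use duality and take all Fourier transforms nonnegative. Decompose into $L^2$-normalized pieces with $|\xi|\sim N_j$ and $\varpi\sim L_j\gtrsim N_j^{2\alpha}$. Let $N=\max N_j$ and $\e=(\alpha-1)/5$. Two of the $N_j$ are comparable to $N$, so the two largest $L_j$ are $\gtrsim N^{2\alpha}$.

For $Q$, \eqref{res} gives $L_{\max}\gtrsim N^4N_{\min}$. By Bernstein's inequality in $t$ and in $x$, the trilinear form is at most
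\[
CN^3N_{\min}^{1/2}L_{\min}^{1/2}\lesssim(L_1L_2L_3)^{1/2}L_{\max}^{-\e}N^{1-\alpha+5\e}.
\]
For the cubic term, put the two pieces with largest $L_j$ in $L^2$ and the others in $L^\infty$. This gives the bound $C(L_1L_2L_3L_4)^{1/2}L_{\max}^{-\e}N^{2-2\alpha+2\alpha\e}$. Neither power of $N$ is positive. If $b\ge1/2-\e/5$, both bounds are $\lesssim L_{\max}^{-\e/5}\prod L_j^b$, and the dyadic sums converge. The case $s>0$ follows from $|\sum\xi_j|^s\lesssim\sum|\xi_j|^s$.
\end{proof}

Fix such a $b$ with $2\alpha b\ge1$. We call $u\in C([0,T];H_0^0)$ \emph{admissible} if $1_{[0,T]}u\in X^{0,b}$. Then $u\in L^2(0,T;H^1)$, so $Pu$ is a distribution. Admissibility is preserved by continuous concatenation and by $u\mapsto u(T-t,-x)$. It holds whenever $u\in L^2(0,T;H_0^2)$ and $\Lambda u\in L^2(0,T;L^2)$.

The last estimate is needed only for Theorem \ref{T1}(ii). Let $\Op(m;u)$ have matrix $m(j,y)\hat u(j)$, where $j=\xi-\eta$ and $y=(\xi+\eta)/2$. Take an even bump function $\chi_0$, equal to one on $[-1,1]$ and supported in $[-2,2]$. For a large $N_0$ put
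\begin{gather*}
\chi(j,y)=\chi_0(20j/y)(1-\chi_0(y/N_0)),\qquad l(j,y)=2\chi(j,y)\,q(j,y-j/2),\\
\mathcal L_{u,a}=\Op(l;u)+\partial_x\Op(\chi;a).
\end{gather*}

\begin{lemma}\label{Lpara}
Let $s>3/2$, $R>0$, $0\le\sigma\le s+1$, and let $N_0$ be large in terms of $s$ and $R$. Let $u,a\in L^\infty(0,T;H^s)$ be real, with $[u]=0$, $\|u(t)\|_s\le R$ and $\Lambda u\in L^2(0,T;H^{s-3})$. For $w_0\in H_0^\sigma$ and $f\in L^1(0,T;H_0^\sigma)$, the problem $(\Lambda+\mathcal L_{u,a})w=f$, $w(0)=w_0$, has a solution in $C([0,T];H_0^\sigma)$, unique in $L^\infty(0,T;H_0^\sigma)$. It satisfies
\[
\|w(t)\|_\sigma\le2e^{C\int_0^t(1+\|a\|_s+\|\Lambda u\|_{s-3})}\Big(\|w_0\|_\sigma+\int_0^t\|f\|_\sigma\Big).
\]
\end{lemma}

\begin{proof}
We first prove the estimate for regular $w$ and $|\sigma|\le s+11$. We use $\sum|j||\hat u(j)|\lesssim\|u\|_s$ throughout. Conjugation by $D^\sigma$ replaces $l$ by another purely imaginary symbol $l_\sigma$ of order three, so it suffices to estimate the $L^2$ norm. Let $\mathcal L=\Op(l_\sigma;u)$. Then $\mathcal L+\mathcal L^*$ has symbol $l_\sigma(j,y)-l_\sigma(-j,y)=O(|j|y^2)$. On its support $|\Omega(j,y-j/2)|\approx|j|y^4$. Define $m$ by
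\[
-i\,\Omega(j,y-j/2)\,m(j,y)=l_\sigma(j,y)-l_\sigma(-j,y),\qquad j\ne0 .
\]
It is real and even in $j$, with $m=O(y^{-2})$ and $\partial_ym=O(|y|^{-3})$. Thus $\mathcal M=\Op(m;u)$ is self-adjoint, $\|\mathcal M\|\le1/3$ for large $N_0$, and
\[
[\Lambda,\mathcal M]=\mathcal L+\mathcal L^*+\Op(m;\Lambda u).
\]
In the time derivative of $((1+\mathcal M)w,w)$ the terms $\mathcal L+\mathcal L^*$ cancel. Apart from the contributions of $a$ and $f$, what remains is the quadratic form of
\[
\Op(m;\Lambda u)-[\mathcal M,\mathcal L]-(\mathcal L+\mathcal L^*)\mathcal M .
\]
The first operator has norm $\lesssim\sum j^{-2}|\widehat{\Lambda u}(j)|\lesssim\|\Lambda u\|_{s-3}$. The third is bounded. By the mean value theorem in $y$, the coefficient of $\hat u(j_1)\hat u(j_2)$ in the commutator is $O(|j_1|+|j_2|)$, so the second is bounded too. The operator containing $a$ has order one, and its symmetric part and its product with $\mathcal M$ have norm $\lesssim\|a\|_s$. Gronwall's lemma gives the estimate.

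The estimate holds uniformly when $\chi$ is multiplied by $\chi_0(y/n)$, which makes $\mathcal L_{u,a}$ bounded. Letting $n\to\infty$ gives existence for smooth data, and density gives it in general. Uniqueness follows from the estimate with $\sigma-5$ in place of $\sigma$.
\end{proof}

\section{Exponential Stabilization}\label{S3}

We first solve the closed-loop problem
\begin{equation}\label{closed}
Pu=-GD^{2\alpha}Gu,\qquad u(0)=u_0 .
\end{equation}

\begin{proposition}\label{Plwp}
Let $s\ge0$ and $R>0$. There are $T,C>0$ such that, for $u_0\in H_0^s$ with $\|u_0\|\le R$, \eqref{closed} has an admissible solution with
\[
\|u\|_{C([0,T];H^s)}+\|u\|_{L^2(0,T;H^{s+\alpha})}\le C\|u_0\|_s .
\]
Admissible solutions are unique, also when a given source is added to \eqref{closed}.
\end{proposition}

\begin{proof}
Map $u$ to $1_{[0,T]}v$, where $(\Lambda+\mathsf a(D))v=-\mathcal Ou-\mathcal N(u)$ and $v(0)=u_0$. By Lemmas \ref{Llin} and \ref{Lmult}, for small $T=T(s,R)$ this is a contraction of
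\[
\{u:\|u\|_{X^{0,b}}\le R,\ \|u\|_{X^{s,b}}\le\|u_0\|_s\}
\]
in the metric of $X^{0,b}$. Lemma \ref{Llin} gives the stated bound. The same estimates, applied to the difference of two solutions on successive short intervals, give uniqueness.
\end{proof}

Suppose that $u$ solves \eqref{closed} on $[0,1]$ with $\|u(t)\|\le R$. The proposition gives a gain of $\alpha$ derivatives at some time in any short interval, and this gain persists. Repeating the argument, we obtain for all $s,n\ge0$ and $0<t_0\le1$
\begin{equation}\label{smooth}
\sup_{[0,1]}\|u\|_s\le C(s,R)\|u_0\|_s,\qquad \sup_{[t_0,1]}\|u\|_n\le C(n,R,t_0)\|u_0\| .
\end{equation}
In the same way, every admissible solution of \eqref{closed} is smooth for $t>0$.

\begin{proof}[Proof of Theorem \ref{T2}]
Take $\alpha=3/2$. By \eqref{smooth} and time translation, it suffices to treat $s=0$.

\noindent{\it (Small data.)} There is $r_0>0$ such that, for $\|u_0\|\le r_0$, Proposition \ref{Plwp} can be iterated up to $t=1$ and $\|u(1)\|_3\le C\|u_0\|$ is small enough for Theorem A(ii) with $s=3$. The solution given by that theorem is admissible. Hence $\|u(t)\|\le Ce^{-\lambda t}\|u_0\|$.

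\noindent{\it (Large data, $c_2=2c_3$.)} For $t>0$ we have $\frac d{dt}\|u\|^2=-2\|D^{3/2}Gu\|^2$, so $u$ is global. We claim that there is $\delta>0$ such that
\[
\|u_0\|\le R\ \text{ and }\ \|u(1)\|\ge r_0\quad\text{imply}\quad\int_{1/2}^1\|D^{3/2}Gu\|^2dt\ge\delta .
\]
Otherwise \eqref{smooth} and compactness give a smooth $u$ on $[1/2,1]\times\T$ with $Gu=0$, $Pu=0$, $[u]=0$ and $\|u(1)\|\ge r_0$. On $\{g>0\}$ this function depends only on $t$, so the equation makes it a constant $u_*$ there. The function $w=u-u_*$ solves an equation $w_t-\partial_x^5w+\sum_{j\le3}a_j(t,x)\partial_x^jw=0$ with smooth coefficients. By Saut and Scheurer \cite{SS}, a smooth solution of such an equation that vanishes on an open rectangle vanishes for all $x$ at the same times. Thus $u\equiv u_*=0$, a contradiction.

It follows that $\|u(t)\|\le r_0$ after a time depending only on $R$. The small data case then applies.
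\end{proof}

\section{Approximate Controllability}\label{S4}

In this section the equation is posed on a compact interval $I\subset\R$, with no boundary condition. The goal is the following statement.

\begin{proposition}\label{Papp}
Suppose that $c_0,\dots,c_3$ are not all zero. Given $u_0\in C^\infty(I)$, $n\in\N$ and $T,\delta>0$, there are $T'\in(0,T)$ and $u\in C^\infty([0,T']\times I)$ with $Pu=0$, $u(0)=u_0$ and $\|u(T')\|_{H^n(I)}<\delta$.
\end{proposition}

We first describe the averaged equations. Since we shall sometimes average twice, we allow $\beta_0,\beta_1,c_0$ to be functions of $t$, bounded with all their derivatives. The constant in \eqref{Gamma} is $\Gamma=2c_1-\frac25\nu(c+d)$. Put
\begin{gather*}
\gamma_1=-\tfrac15(2d-c)(c+d),\qquad \gamma_2=\tfrac2{25}\nu(c^2+cd-3d^2),\\
\gamma_3=\tfrac6{25}d\nu\beta_0-\tfrac15(3d-c)c_0 .
\end{gather*}
Let $b\in C_c^\infty(0,T)$ be real and $m=b^2$. The wave will have amplitude $k^rb$, where $r=0$ is always allowed, $r=1$ is allowed if $\Gamma=0$, and $r=2$ is allowed if $c_1=c_2=c_3=0$ and $c_0$ is constant. Set
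\begin{equation}\label{Pm}
P^mv=Pv+\begin{cases}
\Gamma mv_x,& r=0,\\
m(\gamma_1v_{xxx}+\gamma_2vv_x+\gamma_3v_x)+\gamma_4m^2v_x,& r=1,\\
-\frac35c_0^2mv_x,& r=2 .
\end{cases}
\end{equation}
The constant $\gamma_4$ depends only on $c_1,c_2,c_3$. It is defined in the proof of Lemma \ref{Lprof}, and its value will not matter. Let $\Sigma=[0,T]\times I$.

\begin{proposition}\label{Pavg}
Let $\tilde v\in C^\infty(\Sigma)$ solve $P^m\tilde v=0$. For all $n$ and $\delta>0$ there is $u\in C^\infty(\Sigma)$ with $Pu=0$, $u(0)=\tilde v(0)$ and $\|u(T)-\tilde v(T)\|_{H^n(I)}<\delta$.
\end{proposition}

The proof needs three lemmas. By a \emph{series} we mean a formal Laurent series in $k^{-1}$ whose coefficients are trigonometric polynomials in $\theta$ with coefficients in $C_b^\infty(\R^2)$. For a series, $O(k^j)$ means that no higher power of $k$ occurs. Let $\PP$ be obtained from $P$ by replacing $\partial_t$ with $\partial_t+k^5\partial_\theta$ and $\partial_x$ with $\mathcal D=\partial_x+k\partial_\theta$. This corresponds to the substitution $\theta=k^5t+kx$.

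Let $\Pi_0,\Pi_1,\Pi_2$ project onto the harmonics $e^{in\theta}$ with $n=0$, $|n|=1$ and $|n|\ge2$. Take an open interval $I'\supset I$ and $\zeta\in C_c^\infty(\R)$ equal to one on $I'$. Put $Jf=\zeta\int_{-\infty}^x\zeta f$ and
\[
\mathcal A=k^5(\partial_\theta-\partial_\theta^5)\Pi_2-5k^4\partial_x\Pi_1,\qquad
\mathcal B=k^{-5}(\partial_\theta-\partial_\theta^5)^{-1}\Pi_2-\tfrac15k^{-4}J\Pi_1 .
\]
Then $\mathcal{AB}=1-\Pi_0$ on $\R\times I'$. We look for real series
\begin{equation}\label{ansatz}
U=2k^rb\cos\theta+v+W,\qquad v=\Pi_0U=O(1),\qquad W=O(k^{r-1}).
\end{equation}
The linearization of $\PP$ at such a $U$ is $\PP'=\partial_t+k^5\partial_\theta-\mathcal D^5+\mathcal D\mathbf M$, where $\mathbf M=\sum_{j=0}^2a_j\mathcal D^j$ and
\[
a_2=\beta_0+cU,\qquad a_1=(2c+\nu)\mathcal DU,\qquad a_0=p'(U)+c\mathcal D^2U .
\]
In all three cases there are constants $C_j$, zero unless $r=1$, such that
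\begin{equation}\label{aj}
k^{j-3}a_j=b\,(C_je^{i\theta}+\bar C_je^{-i\theta})+O(k^{-1}).
\end{equation}

\begin{lemma}\label{Lprof}
For each $v$ there is a unique $W$ as in \eqref{ansatz} with
\begin{equation}\label{Weq}
W=-\mathcal B(\PP U-\mathcal AW).
\end{equation}
It vanishes for $t\notin\operatorname{supp}b$. Put $E(v)=\Pi_0\PP U$. On $\R\times I'$,
\[
\PP U=E(v)=E_0(v)+O(k^{-1}),\qquad E_0(v):=P^m(v+\mu m),
\]
where $\mu=0,\ \nu/5,\ c_0/5$ for $r=0,1,2$ respectively.
\end{lemma}

\begin{proof}
{\it (Existence.)} At $W=0$ the first harmonic of $\PP U$ is $O(k^{r+3})$ and the higher ones are $O(k^{r+4})$. So the right side of \eqref{Weq} is $O(k^{r-1})$. By \eqref{aj}, $\PP'-\mathcal A=O(k^4)$ and $\Pi_1(\PP'-\mathcal A)\Pi_1=O(k^3)$. Hence
\[
\mathcal K=\mathcal B(\PP'-\mathcal A)(1-\Pi_0)
\]
is $O(1)$, and its leading term $\mathcal K_0$ satisfies $\mathcal K_0=\Pi_1\mathcal K_0\Pi_2$. A product of two such operators is $O(k^{-1})$. Iteration of \eqref{Weq} therefore gains a power of $k$ every two steps and determines $W$. The construction is local in $t$, which gives the claim about the support. Applying $\mathcal A$ to \eqref{Weq} gives $(1-\Pi_0)\PP U=0$ on $\R\times I'$.

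\noindent{\it (Form of the mean equation.)} Write $E(v)=Pv+\Phi_x$, where $\Phi$ is the mean flux carried by $U-v$. By continuity it suffices to compute $\Phi_x$ at times when $b\ne0$. Let $A_n$ be the coefficient of $e^{in\theta}$ in $U$. Put
\[
A=A_1,\qquad e=|A|^2,\qquad \psi=A_x/A,\qquad \kappa=ik,\qquad B=\beta_0+cv .
\]
Then $e=k^{2r}(m+O(k^{-1}))$, $\psi=O(k^{-1})$ and $A_t/A=b'/b+O(k^{-1})$. With $Y_j=(\kappa+\psi+\partial_x)^j1$, the equation for the first harmonic and the mean flux are
\begin{align}
Y_5&=\kappa^5+A_t/A+BY_3+c_2v_xY_2+(c_2v_{xx}+p')Y_1+cv_{xxx}+p''v_x+\mathcal Y,\label{ric}\\
\Phi&=p''e+ce_{xx}+\nu|\kappa+\psi|^2e+e\mathcal Z.\label{flux}
\end{align}
Here $p',p''$ are evaluated at $v$. The term $\mathcal Y$ collects what is nonlinear in $U-v$, and $\mathcal Z$ collects what contains a harmonic with $|n|\ge2$.

We control $\mathcal Y$ and $\mathcal Z$ by homogeneity. Give $k,\partial_x,\psi$ weight $1$, $\partial_t$ weight $5$, $\beta_0$ weight $2$ and $\beta_1$ weight $4$. Give $v$ and $A$ weight $w$ and $c_0$ weight $4-w$, where $w=2$ if $r\le1$ and $w=4$ if $r=2$. Then $\PP$ is homogeneous, commutes with shifts of $\theta$, and has real coefficients in terms of $\kappa$. The quantity $y=e/k^w$ is $O(1)$ and has weight $w$. The equations for $|n|\ge2$ determine those harmonics by iteration, without any integration, and $A_n$ is $A^n\kappa^{-w(n-1)}$ times a series of weight zero for $n\ge2$. Consequently
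\[
\mathcal Y=y\kappa^{5-w}\sum_{j\ge0}\kappa^{-j}\pi_j,\qquad
\mathcal Z=y\kappa^{4-2w}\sum_{j\ge0}\kappa^{-j}\tilde\pi_j .
\]
Here $\pi_j,\tilde\pi_j$ are real polynomials of weight $j$ in $y,v,\psi,\bar\psi,A_t/A,\bar A_t/\bar A$, the coefficients $\beta_0,\beta_1,c_0$, and their derivatives.

The leading term in \eqref{ric}, after $\kappa^5$ cancels, is $5\kappa^4\psi$. We solve recursively, removing derivatives of $y$ by $y_x=y(\psi+\bar\psi)$. This gives
\[
\psi=\sum_{j=1}^4\kappa^{-j}\psi_j+O(k^{-5}),
\]
where $\psi_j$ is a real polynomial of weight $j+1$ in $y,\beta_0,\beta_1,c_0,b'/b$ and the $\partial_x^iv$. Substituting in \eqref{flux}, we find that $\Phi_x/e$ is, up to $O(k^{-w-1})$, a sum over $j\le w$ of $\kappa^{-j}$ times such polynomials of weight $j+5-w$. Since $\Phi_x/e$ is real, only even $j$ contribute, and these have odd weight at most five. The only such monomial containing $y$ is $yv_x$, and it occurs only for $w=j=2$. Thus $\mathcal Y$ and $\mathcal Z$ may be dropped, except that for $r\le1$ they add a term $\gamma k^{-2}yv_x$ to $\Phi_x/e$. The constant $\gamma$ depends only on $c_1,c_2,c_3$.

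\noindent{\it (The coefficients.)} With $\mathcal Y=0$, the powers $\kappa^3,\dots,\kappa^0$ of \eqref{ric} give
\begin{gather*}
5\psi_1=B,\qquad 5\psi_2=dv_x,\qquad 5\psi_3=\tfrac15B^2+p'-dv_{xx},\\
5\psi_4=\tfrac15(d-3c)Bv_x-p''v_x+b'/b .
\end{gather*}
With $\mathcal Z=0$ it follows that
\begin{align*}
e_x/e&=-\tfrac25dv_xk^{-2}+2\psi_4k^{-4}+O(k^{-5}),\\
\Phi/e&=\nu k^2+p''-\tfrac25\nu B+k^{-2}\big(\tfrac3{25}\nu B^2+\tfrac25\nu p'-\tfrac25d^2v_{xx}\big)+O(k^{-3}).
\end{align*}
Restoring the term with $y$, we obtain for $r\le1$
\[
\frac{\Phi_x}e=\Gamma v_x+k^{-2}\Big(-\tfrac25d^2v_{xxx}+\big(\tfrac6{25}d\nu B-\tfrac25dp''+\gamma y\big)v_x+\tfrac25\nu\frac{b'}b\Big)+O(k^{-3}).
\]
This proves the case $r=0$. For $r=1$ we have $\Gamma=0$, so up to $O(k^{-1})$
\[
E(v)=Pv+\tfrac15\nu m'+m\Big(-\tfrac25d^2v_{xxx}+\big(\tfrac6{25}d\nu B-\tfrac25dp''\big)v_x\Big)+\gamma m^2v_x .
\]
Substitute $v=\tilde v-\nu m/5$ and use $c_1=\nu(c+d)/5$. The result is $P^m\tilde v$, where we define $\gamma_4$ as the total coefficient of $m^2\tilde v_x$. For $r=2$ we have $\Phi=c_0e$ after dropping $\mathcal Z$, so
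\[
\Phi_x=-\tfrac25c_0^2mv_x+\tfrac15c_0m'+O(k^{-1}).
\]
The substitution $v=\tilde v-c_0m/5$ gives $P^m\tilde v$.
\end{proof}

We next introduce the spaces in which the linearized equation is solved. Put $\rho=1+|\xi|+|\tau|^{1/5}$ and let $\sigma\ge12$. Let $\HH^n$ consist of the distributions $f$ on $\R^2$, supported in $t\ge0$, for which $\rho^n$ times the Fourier transform of $e^{x-\sigma t}f$ lies in $L^2$. Symbols refer to this weighted transform. An operator has \emph{order} $\le a$ if it is bounded from $\HH^{n+a}$ to $\HH^n$ for all real $n$.

The operator $L_0=\partial_t-\partial_x^5$ has symbol $\ell=\sigma+i\tau-(i\xi-1)^5$, with real part $\sigma+5\xi^4-10\xi^2+1>0$. Hence $L_0^{-1}$ preserves support in $t\ge0$, and
\begin{equation}\label{ell}
|\ell|\approx\sigma+\xi^4+|\tau-\xi^5|\gtrsim\sigma+\rho^4 .
\end{equation}
If $\mathcal T$ has order $\le-1$ and $1+\mathcal T$ is invertible on $\HH^0$, the identity
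\begin{equation}\label{boot}
(1+\mathcal T)^{-1}=\sum_{i<2j}(-\mathcal T)^i+\mathcal T^j(1+\mathcal T)^{-1}\mathcal T^j
\end{equation}
bounds the inverse on $\HH^n$ for $|n|\le j$.

Let $\tilde v$ be as in Proposition \ref{Pavg}, and extend $\tilde v-\mu m$ to $v_0\in C_c^\infty(\R^2)$. The linearization $E_0'(v_0)$ is $L_0$ plus a third order differential operator in $x$ with coefficients in $C_b^\infty$. By \eqref{ell}, $\partial_x^iL_0^{-1}$ has norm $O(\sigma^{-1/4})$ on $\HH^0$ for $i\le3$. Fix $\sigma$ large. Then a Neumann series and \eqref{boot} show that $E_0'(v_0)$ has an inverse $S_0$ of order $\le-4$.

Take $\zeta_1\in C_c^\infty(\R\times I')$ equal to one near $\Sigma$. For $j\ge1$ define inductively $v_j=-\zeta_1S_0(\zeta_1f_j)$, where $f_j$ is the coefficient of $k^{-j}$ in $E(\sum_{i<j}k^{-i}v_i)$. These functions are smooth and vanish for $t\le0$. From now on $v=\sum_{j\ge0}k^{-j}v_j$, and $U$ is the series of Lemma \ref{Lprof}. By construction
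\begin{equation}\label{formal}
\PP U=0\quad\text{on }\Sigma .
\end{equation}

\begin{lemma}\label{Llow}
There is a formal series $Z=\sum_{j\ge0}k^{-j}Z_j$ such that $\PP'Zf=f$ on $\R\times I'$ for functions $f$ of $(t,x)$. Each $Z_j$ is a trigonometric polynomial in $\theta$ whose coefficients are operators of order $\le\frac54j-4$.
\end{lemma}

\begin{proof}
Let $\Psi^a$ denote the pseudodifferential operators in $x$ of degree $a$ that depend smoothly on $t$, have uniform symbol bounds, and have kernels supported in a strip $|x-x'|\le C$. They have order $\le\max(a,0)$, and $J\in\Psi^{-1}$. Let $\fA^a$ be the class of formal sums
\[
\sum_{j\ge0}\ \sum_{0\le4i\le j}k^{-j}T_{ji}\partial_t^i,\qquad T_{ji}\in\Psi^{a+j-4i}.
\]
We allow each $T_{ji}$ to be a band matrix of such operators acting on the harmonics. Then $\fA^a\fA^{a'}\subset\fA^{a+a'}$ and $k^{-1}\in\fA^{-1}$. For an element of $\fA^0$, the entries of the coefficient of $k^{-j}$ have order $\le5j/4$. The definitions and \eqref{aj} give
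\begin{gather*}
\mathcal B\in k^{-4}\fA^{-1},\qquad \PP'-\mathcal A\in k^4\fA^1,\qquad \mathcal D\in k\fA^0,\\
\mathbf M\in k^3\fA^0,\qquad \Pi_0\mathbf M\Pi_0\in k^3\fA^{-1}.
\end{gather*}
Let $W'$ and $E'$ be the derivatives of $W$ and $E$ with respect to $v$. Differentiating \eqref{Weq} gives $W'=-\mathcal KW'-\mathcal B\mathcal D\mathbf M\Pi_0$, with $\mathcal K\in\fA^0$ and $\mathcal K^2=O(k^{-1})$. Hence $W'\in\fA^{-1}$, and
\[
E'-L_0=\partial_x\Pi_0\mathbf M(1+W')\Pi_0\in k^3\fA^0 .
\]
For $j\ge1$ the coefficient $E'_j$ of $k^{-j}$ in $E'$ therefore has order $\le\frac54(j+3)\le\frac54j+4$. Differentiating the identity of Lemma \ref{Lprof}, we get on $\R\times I'$
\[
\PP'(1+W')z=E_0'(v_0)z+\sum_{j\ge1}k^{-j}E'_jz .
\]
Put $S_j=-S_0\sum_{i=1}^jE'_iS_{j-i}$. By induction $S_j$ has order $\le\frac54j-4$. The series $Z=(1+W')\sum_{j\ge0} k^{-j}S_j$ has the required properties.
\end{proof}

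Now let $k$ be a large number and $N\ge5$ an integer. Let $u^N$ and $Z^N$ be obtained from $U$ and $Z$ by discarding the powers below $k^{-N}$ and setting $\theta=k^5t+kx$. Constants may depend on $N$, but \emph{the exponents denoted $C_n$ do not}. The linearization of $P$ at $u^N$ is
\[
L=L_0+\partial_xM,\qquad M=\sum_{j=0}^2a_j\partial_x^j,
\]
where the $a_j$ now satisfy \eqref{aj} in $L^\infty(\R^2)$. Multiplication by $e^{i\theta}$ has norm $O(k^{|n|})$ on $\HH^n$.

The operator $Z^N$ is an accurate inverse of $L$ for $\rho\ll k^{4/5}$. The next lemma shows that the wave is a perturbation for $\rho\gg k^{3/4}$. To separate these overlapping ranges, put $K=k^{7/9}$ and define the multipliers
\[
\Theta=\big(1+K^{-5}(\sigma+i\tau+|\xi|^5)\big)^{-N},\qquad \mathcal R=L_0^{-1}(1-\Theta).
\]
Both preserve real functions and support in $t\ge0$. We have $|\Theta|\lesssim(1+\rho/K)^{-5N}$ and $|1-\Theta|\lesssim\min(1,\rho^5/K^5)$. By \eqref{ell}, $|\mathcal R|\lesssim(K^4+|\ell|)^{-1}$.

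\begin{lemma}\label{Lhigh}
For large $k$, the operator $1+\partial_xM\mathcal R$ has an inverse of order $\le0$, whose norm on $\HH^n$ is $O(k^{C_n})$.
\end{lemma}

\begin{proof}
Put $\mathcal T=M\mathcal R\partial_x$, which has order $\le-1$. Since
\[
(1+\partial_xM\mathcal R)^{-1}=1-\partial_x(1+\mathcal T)^{-1}M\mathcal R,
\]
it suffices by \eqref{boot} to invert $1+\mathcal T$ on $\HH^0$ with norm $O(k)$. Write $\mathcal T=\sum_j\tilde a_jm_j$, where $\tilde a_j=k^{j-3}a_j$ and the multipliers $m_j$ satisfy
\[
|m_j|\lesssim\Upsilon:=\frac{k\langle\xi\rangle(k+|\xi|)^2}{K^4+|\ell|}\lesssim\frac{k^3}{K^3}=k^{2/3}.
\]
We claim that, on the weighted space $L^2(\R^2)$,
\begin{equation}\label{claim}
\|\Upsilon^{1/2}\tilde a_j\Upsilon^{1/2}\|\to0\qquad\text{as }k\to\infty .
\end{equation}
Granting this, factor each $m_j$ as $\Upsilon^{1/2}$ times a bounded multiplier times $\Upsilon^{1/2}$. Then $\|\mathcal T^i\|\le Ck^{2/3}2^{-i}$ for large $k$ and all $i\ge1$, and the Neumann series converges.

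The remainder in \eqref{aj} contributes $O(k^{-1/3})$ to \eqref{claim}. By taking adjoints, it remains to treat $be^{i\theta}$. Expand $b$ in a Fourier integral. The resulting norm is at most
\[
C\int|\hat b(\eta)|\sup_{\tau,\xi}\big(\Upsilon(\tau,\xi)\Upsilon(\tau',\xi')\big)^{1/2}d\eta,\qquad
\tau'=\tau+k^5+\eta,\quad\xi'=\xi+k .
\]
The range $|\eta|>k$ is negligible because $\hat b$ decays rapidly. For $|\eta|\le k$, let $X_-\le X_+$ be $|\xi|$ and $|\xi'|$ in increasing order, so that $k/2\le X_+\le X_-+k$. The identity
\[
(\tau'-\xi'^5)-(\tau-\xi^5)=\eta-\tfrac52k\xi\xi'(\xi^2+\xi'^2+k^2)
\]
and \eqref{ell} show that the larger of $|\ell(\tau,\xi)|$ and $|\ell(\tau',\xi')|$ is $\gtrsim k\langle X_-\rangle X_+^3$. The smaller is $\gtrsim X_-^4$. Therefore
\[
\Upsilon(\tau,\xi)\Upsilon(\tau',\xi')\lesssim\frac{k^2\langle X_-\rangle X_+^5}{k\langle X_-\rangle X_+^3\,(K^4+X_-^4)}
\lesssim\frac{k^3}{K^4}+\frac k{K^2}\lesssim k^{-1/9}.
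\]
This proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pavg}]
We may assume $n\ge4$. Put
\[
\mathcal S=(\mathcal R+Z^N\Theta)(1+\partial_xM\mathcal R)^{-1},\qquad \mathcal Ef=\zeta_1(L\mathcal Sf-f).
\]
For $0\le a\le5N$, $\Theta$ gains $a$ derivatives at cost $O(K^a)$. Since $K^{5/4}=k^{35/36}$, Lemmas \ref{Llow} and \ref{Lhigh} show that $\mathcal S:\HH^n\to\HH^{n+4}$ has norm $O(k^{C_n})$.

If $f_1=(1+\partial_xM\mathcal R)^{-1}f$, then $L\mathcal Rf_1=f-\Theta f_1$. Hence $\mathcal Ef=\zeta_1(LZ^N-1)\Theta f_1$. By Lemma \ref{Llow}, $\zeta_1(LZ^N-1)$ is $k^{4-N}$ times a polynomial in $k^{-1}$ and $e^{\pm i\theta}$ whose coefficients have order $\le\frac54N+1$. Therefore
\[
\|\mathcal E\|_{\HH^n\to\HH^{n+1}}\lesssim k^{C_n-N/36}.
\]

By \eqref{formal}, $Pu^N$ agrees on $\Sigma$ with the sum of its terms carrying a power $k^{-j}$, $j\ge N-4$. These terms vanish for $t\le0$. Let $f_0$ be their sum multiplied by $\zeta_1$. Then $f_0$ belongs to every $\HH^{n'}$, and $\|f_0\|_{\HH^n}\lesssim k^{n+4-N}$. Put
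\[
\mathcal Q(w)=\zeta_1\big(P(u^N+w)-Pu^N-Lw\big).
\]
This is a sum of quadratic and cubic terms, each factor having at most three $x$-derivatives. Since $\rho^{-n}\in L^2(\R^2)$, the unweighted version of $\HH^n$ is an algebra, and the weight is harmless on $\operatorname{supp}\zeta_1$. Thus $\mathcal Q$ maps $\HH^{n+4}$ to $\HH^{n+1}$, with Lipschitz constant $O(k^{C_n}\delta')$ on balls of radius $\delta'\le1$.

Choose $N$ large in terms of $n$, and then $k$ large. The map
\[
f\mapsto-f_0-\mathcal Ef-\mathcal Q(\mathcal Sf)
\]
is a contraction of the real ball of radius $k^{-N/2}$ in $\HH^n$. It gains one derivative in every $\HH^{n'}$ with $n'\ge n$, so its fixed point $f$ is smooth. The function $u=u^N+\mathcal Sf$ is smooth and solves $Pu=0$ on $\Sigma$.

Near $t=0$ and $t=T$ both $b$ and $W$ vanish. The functions $\mathcal Sf$ and $v_j$, $j\ge1$, vanish at $t=0$, so $u(0)=\tilde v(0)$. The trace at $t=T$ maps $\HH^{n+4}$ to $H^n(I)$, so
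\[
\|u(T)-\tilde v(T)\|_{H^n(I)}\lesssim k^{-1}+k^{C_n-N/2}.
\]
This tends to zero as $k\to\infty$.
\end{proof}

We return to constant coefficients. When $m$ is large, the added terms in \eqref{Pm} govern the evolution for a short time. The next lemma makes this precise.

\begin{lemma}\label{Lfast}
For $i=1,2,3$, let $a_i^\e\in C^\infty[0,1]$ converge uniformly to $a_i\in C^\infty[0,1]$ as $\e\to0$. Let $V\in C^\infty([0,1]\times I)$ solve
\[
V_t+a_1V_{xxx}+a_2VV_x+a_3V_x=0,
\]
and let $n\ge4$. For small $\e$, the equation
\[
v_t+a_1^\e v_{xxx}+a_2^\e vv_x+a_3^\e v_x+\e\big(-\partial_x^5v+\partial_x\mathcal F(v)\big)=0
\]
has a solution $v^\e\in C^\infty([0,1]\times I)$ with $v^\e(0)=V(0)$, and $v^\e(1)\to V(1)$ in $H^n(I)$.
\end{lemma}

\begin{proof}
Put $v=V+e^{-\e x}z$. The equation becomes
\begin{multline*}
z_t-\e\partial_x^5z+5\e^2\partial_x^4z+a_1^\e\partial_x^3z\\
=f_\e+F_0(z)+F_1(z)z_x+\e F_2(z,z_x,z_{xx})+\e F_3(z)z_{xxx}.
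\end{multline*}
Here $f_\e\to0$ in $C([0,1];H^n(I))$, and the $F_i$ are polynomials with $F_0(0)=F_2(0)=0$. Their coefficients are smooth in $(t,x)$, with $x$-derivatives bounded uniformly in $\e$. Extend $f_\e$ and these coefficients to compactly supported functions of $x\in\R$, keeping these properties, and take $z(0)=0$.

The linear part is fourth order parabolic and the right side has order three. So there is a smooth local solution, which persists while $\|z\|_{H^n(\R)}$ is bounded. While $\|z\|_n\le1$, with norms now taken on $\R$, integration by parts gives
\[
\frac d{dt}\|z\|_n^2+10\e^2\|z_{xx}\|_n^2\le C\e\|z\|_{n+1}^2+C\|z\|_n^2+\|f_\e\|_n^2 .
\]
In the term with $F_3$ we have used that $\int F\,w\,w_{xxx}=\frac32\int F_xw_x^2-\frac12\int F_{xxx}w^2$. Finally
\[
C\e\|z\|_{n+1}^2\le\e^2\|z_{xx}\|_n^2+C'\|z\|_n^2,
\]
with $C'$ independent of $\e$. By Gronwall's lemma, $z$ exists on $[0,1]$ for small $\e$ and tends to zero in $C([0,1];H^n)$.
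\end{proof}

\begin{proof}[Proof of Proposition \ref{Papp}]
Assume $n\ge4$ and extend $u_0$ to $V_0\in C_c^\infty(\R)$. We take $T'=\e$ and $m(t)=\e^{-a}b_*(t/\e)^2$, with $b_*\in C_c^\infty(0,1)$ and $a\in\{1/2,1\}$. After rescaling time by $\e$, the averaged equation has the form treated in Lemma \ref{Lfast}. By that lemma and Proposition \ref{Pavg}, it suffices to choose $b_*$ so that the limit equation has a smooth solution with $V(0)=u_0$ and $\|V(1)\|_{H^n(I)}<\delta/2$.

\noindent{\it (Case $\Gamma\ne0$, or $c_1=c_2=c_3=0$.)} Take $r=0$ or $r=2$ respectively, and $a=1$. The limit equation is $V_t+a_3(t)V_x=0$, where $a_3$ is a nonzero multiple of $b_*^2$. For $b_*$ large enough, $V=V_0(x-\int_0^ta_3)$ vanishes on $I$ at $t=1$.

In the remaining cases $\Gamma=0$ and $(c,d)\ne(0,0)$, and we take $r=1$.

\noindent{\it (Case $\gamma_4\ne0$.)} Take $a=1/2$. The limit is the same transport equation with $a_3=\gamma_4b_*^4$.

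\noindent{\it (Case $\gamma_4=\gamma_1=0$.)} Now $c\ne0$, and $d=-c$ or $d=c/2$. In both cases $(3d-c)\gamma_2\ne0$. The operator $P^m$ differs from $P$ only in $\beta_1$ and in the replacement of $c_0$ by $c_0+\gamma_2m$. We may therefore average it again, obtaining
\[
(P^m)^mv=Pv+2m(\gamma_2vv_x+\gamma_3v_x)-\tfrac15(3d-c)\gamma_2m^2v_x .
\]
With $a=1/2$ the limit is again a nontrivial transport equation. We conclude by applying Proposition \ref{Pavg} first to $P^m$ and then to $P$.

\noindent{\it (Case $\gamma_4=0$, $\gamma_1\ne0$.)} Take $a=1$. The limit equation is solved by $V(t)=Y(\int_0^tb_*^2)$, where
\[
Y_t+\gamma_1Y_{xxx}+\gamma_2YY_x+\gamma_3Y_x=0 .
\]
Since $\int_0^1b_*^2$ may be as large as we like, it suffices to find a smooth $Y$ on $[0,\infty)\times I$ with $Y(0)=u_0$ that tends to zero in $H^n(I)$. If $\gamma_2=0$, solve on $\R$ with data $V_0$. Every derivative then decays uniformly like $t^{-1/3}$. If $\gamma_2\ne0$, choose $\eta$ with $\gamma_1\eta>0$ and $|\eta||I|<2\pi$, and put
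\[
Y(t,x)=\gamma_2^{-1}\big(\gamma_1\eta^2y(\gamma_1\eta^3t,\eta x)-\gamma_3\big).
\]
The equation becomes $y_t+y_{xxx}+yy_x=0$ on $\eta I$. Extend $y(0)$ smoothly to $\T$ with mean $\gamma_3/(\gamma_1\eta^2)$, and apply Theorem B with a damping supported outside $\eta I$.
\end{proof}

\section{Exact Controllability}\label{S5}

We return to the torus. Proposition \ref{Papp} requires smooth data. For Theorem \ref{T1}(i) the closed loop \eqref{closed} provides them. For part (ii) we need to gain regularity with a control that loses none.

\begin{proposition}\label{Preg}
Let $s>3/2$, $\e=\min(1,s-3/2)$ and $u_0\in H_0^s$. For all small $T>0$ there are $h,u\in C([0,T];H^s)$ with $Pu=Gh$, $u(0)=u_0$ and $u(T)\in H^{s+\e}$.
\end{proposition}

\begin{proof}
{\it (Normal form.)} Write $\mathcal L_u=\mathcal L_{u,c_1u^2}$ and
\[
\mathcal N(u)=\mathcal L_uu+Q^\sharp(u,u)+\mathcal R(u).
\]
Here $Q^\sharp$ is the part of the symmetrized form $Q(u,u)-\Op(l;u)u$ with $\max|\xi_i|>3N_0$. Its symbol $q^\sharp$ is $O(|q|)$ and is supported where $|\xi_1|\approx|\xi_2|$. The remainder $\mathcal R(u)$ consists of finitely many modes and of $c_1\partial_x(u^3/3-\Op(\chi;u^2)u)$. The paralinearization theorem \cite{Bo,Me} states that $u^3/3-\Op(\chi;u^2)u$ is bounded in $H^{2s-1/2}$ when $u$ is bounded in $H^s$, $s>1/2$. So $\mathcal R$ maps bounded sets of $H^s$ to bounded sets of $H^{s+\e}$.

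Let $B$ have symbol $q^\sharp/(i\Omega)$, taken to be zero when $\xi=0$. By \eqref{res} this symbol is $O(|\xi_1|^{-2})$, and
\[
\Lambda B(u,u)=2B(\Lambda u,u)-Q^\sharp(u,u).
\]
By Bernstein's inequality, $B$ maps $H_0^{s_1}\times H_0^{s_2}$ to $H_0^{s_1+s_2+3/2}$ when $s_1+s_2>-2$. Also $\|B(u,u)\|_s\le CN_0^{-2}\|u\|_s^2$.

\noindent{\it (Construction.)} Put $R=3\|u_0\|_s+10$. Fix $N_0$ so that Lemma \ref{Lpara} applies and $\|B(u,u)\|_s\le1$ whenever $\|u\|_s\le R$. For $R'$ to be chosen, let $\mathcal C$ be the set of real $u$ of mean zero with
\[
\|u\|_{L^\infty(0,T;H^s)}\le R,\qquad \|\Lambda u\|_{L^\infty(0,T;H^{s-3})}\le R' .
\]
It is convex and compact in $C([0,T];H^{s'})$, where $s'<s$ is close to $s$. Let $\varphi(t)$ be smooth, equal to one near $0$ and to zero near $T$. Let $w_0\in H_0^s$ be such that $u_0-w_0$ is smooth. Its norm can be taken as small as we like. For $u\in\mathcal C$ solve
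\begin{align*}
(\Lambda+\mathcal L_u)w&=0,&w(0)&=w_0,\qquad h:=2\pi\varphi'w,\\
(\Lambda+\mathcal L_u)y&=Gh+f_u,&y(0)&=u_0-B(u(0),u(0)),
\end{align*}
where $f_u=-\mathcal R(u)-2B(\Lambda u,u)-\mathcal L_uB(u,u)$. The bounds above give $\|f_u\|_{s+\e}\le C(R,R')$. The function $\tilde u=y+B(u,u)$ lies in $C([0,T];H^s)$ and solves
\[
\Lambda\tilde u+\mathcal L_u\tilde u+\mathcal N(u)-\mathcal L_uu=Gh,\qquad \tilde u(0)=u_0 .
\]
If $\|\tilde u\|_s\le R$ and $\|Gh\|_s\le1$, this equation bounds $\|\Lambda\tilde u\|_{s-3}$ by a constant depending only on $R$ and $N_0$. We take that constant as $R'$. Next choose $T$ small, and then $w_0$ small. Lemma \ref{Lpara} gives $\|Gh\|_s\le1$ and $\|\tilde u\|_s\le1+3(\|u_0\|_s+2)\le R$. Thus $u\mapsto\tilde u$ maps $\mathcal C$ into itself. It is continuous, by compactness and the uniqueness in Lemma \ref{Lpara}. Schauder's theorem gives a fixed point $u$, which solves $Pu=Gh$.

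\noindent{\it (Gain of regularity.)} Since $2\pi g-1$ has mean zero, there is $\psi\in C^\infty(\T)$ with $-5\psi'=2\pi g-1$. Put
\[
y_1=\varphi w+\varphi'\big(\psi D^{-4}w-[\psi D^{-4}w]\big).
\]
The commutator $[\Lambda,\psi]$ is $-5\psi'\partial_x^4$ plus a third order operator, and $\mathcal L_u$ has order three. Modulo $L^\infty(0,T;H^{s+1})$ we therefore have
\[
(\Lambda+\mathcal L_u)y_1\equiv\varphi'(1-5\psi')w=gh\equiv Gh .
\]
So $y-y_1$ solves the equation of Lemma \ref{Lpara} with a source in $L^\infty(0,T;H_0^{s+\e})$. Its initial value $u_0-w_0-B(u_0,u_0)$ lies in $H_0^{s+\e}$. Hence $(y-y_1)(T)\in H^{s+\e}$. Since $y_1(T)=0$, we conclude that $u(T)\in H^{s+\e}$.
\end{proof}

\begin{lemma}\label{Luniq}
For $F\in L^2(0,T;H_0^2)$, a solution of $Pu=F$ in $C([0,T];H_0^2)$ is determined by its initial value.
\end{lemma}

\begin{proof}
Let $u_1,u_2$ be two such solutions with the same initial value. Put $z=u_1-u_2$, $u=(u_1+u_2)/2$ and $a=c_1(u_1^2+u_1u_2+u_2^2)/3$. Then $\Lambda u\in L^2(0,T;H^{-1})$ and $\Lambda z+2Q(u,z)+\partial_x(az)=0$. In particular $\|\Lambda z\|_{-3}\le C\|z\|$. We can write
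\[
(\Lambda+\mathcal L_{u,a})z=-Q'(u,z)+f,\qquad \|f\|\le C\|z\|,
\]
where $Q'$ has a symbol $q'=O(|q|)$ supported in $|\xi_1|\gtrsim N_0+|\xi_2|$. Let $B'$ have symbol $q'/(i\Omega)=O(|\xi_1\xi_2|^{-1})$. Young's inequality gives
\begin{gather*}
\|B'(v,z)\|_3\lesssim\|v\|_2\|z\|,\qquad \|B'(v,z)\|\lesssim N_0^{-3}\|v\|_2\|z\|,\\
\|B'(v,z)\|\lesssim\|v\|_{-1}\|z\|,\qquad \|B'(v,z)\|\lesssim\|v\|_2\|z\|_{-3}.
\end{gather*}
For large $N_0$, the function $y=z-B'(u,z)$ satisfies $\|y\|\approx\|z\|$ and
\[
(\Lambda+\mathcal L_{u,a})y=f-B'(\Lambda u,z)-B'(u,\Lambda z)-\mathcal L_{u,a}B'(u,z).
\]
The right side has $L^2$ norm at most $C(1+\|\Lambda u\|_{-1})\|y\|$. Lemma \ref{Lpara} and Gronwall's lemma give $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
{\it (Part (i).)} It suffices to construct an admissible $u$ in the stated class with $Pu=G\tilde h$ and $\tilde h\in L^2(0,T;H^{s-\alpha})$. We can then take $h=\tilde h+D^{2\alpha}Gu$. The change $u\mapsto u(T-t,-x)$ preserves this problem, with $g(x)$ replaced by $g(-x)$. Since zero is an equilibrium, it is enough to steer $u_0$ to zero in time at most $T/2$.

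First follow \eqref{closed} for a time less than $T/6$. By Section \ref{S3}, $u$ and $\tilde h=-D^{2\alpha}Gu$ have the required regularity, and we reach a smooth state $u_*$.

Fix an integer $n\ge s+10$. If $c_0=\dots=c_3=0$, Theorem A(i) and linearity steer $u_*$ to zero in time $T/6$. Otherwise, translate so that $g(0)>0$ and apply Proposition \ref{Papp} to $u_*$ on $I=[0,2\pi]$. This gives a solution $u^\flat$ on $[0,T']\times I$, with $T'<T/6$, whose final value is as small as we like in $H^n(I)$. Take $\zeta\in C_c^\infty(0,2\pi)$ equal to one near $\{g=0\}$, and $\zeta_0\in C_c^\infty(\{g>0\})$ with integral one. Put
\[
\bar u=\zeta u^\flat+(1-\zeta)(1-t/T')u_*,\qquad u=\bar u-\zeta_0\int_\T\bar u\,dx .
\]
Then $u$ is smooth and periodic, $[u]=0$, $u(0)=u_*$ and $\|u(T')\|_n\le C\|u^\flat(T')\|_{H^n(I)}$. The function $F=Pu$ has mean zero and vanishes near $\{g=0\}$. Hence $\tilde h=F/g$ is smooth and $G\tilde h=F$.

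Finally, Theorem A(i) in $H^n$ steers the small state $u(T')$ to zero in time $T/6$. During this stage $u$ is continuous in $H^n$ and $\tilde h$ is square integrable in $H^{n-3}$, so $u$ is admissible. Concatenating the three stages proves (i). Uniqueness follows from Proposition \ref{Plwp}.

\noindent{\it (Part (ii).)} The gain $\e$ in Proposition \ref{Preg} does not decrease as $s$ grows. Finitely many applications therefore steer $u_0$ into $H^{s+3/2}$ in time less than $T/3$, with a control in $L^2_tH^s$. By time reversal, $u_1$ is reached in the same way from a state in $H^{s+3/2}$. Join the two intermediate states in the remaining time by part (i), with $s+3/2$ in place of $s$ and $\alpha=3/2$. The total force there is $G\tilde h$ with $\tilde h\in L^2_tH^s$. Uniqueness for $s\ge2$ is Lemma \ref{Luniq}.
\end{proof}

\end{document}
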